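\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fT}{\mathfrak T}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Halg}{H^*_{\mathrm{alg}}(X)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
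\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\LSym}{LSym}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\begin{document}

\title{Stable Complexes on K3 Surfaces in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to every characteristic $p$ the description of moduli spaces of Bridgeland stable complexes on a K3 surface, including the integral Mukai isometry in crystalline cohomology. A moduli space of dimension $2n$ has the Hodge numbers of a complex Hilbert scheme if and only if its Hodge--de Rham spectral sequence degenerates. This fails precisely when the surface is supersingular of Artin invariant $a$ and $n\geq p^a$. The proof combines Markman's formula for the diagonal with traces valued in Witt vectors.
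\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a projective K3 surface, $\vv$ a primitive Mukai vector with $\vv^2=2n-2$, and $\sigma$ a $\vv$-generic stability condition in the distinguished component $\Stab^\dagger(X)$. Over $\C$, the moduli space $M_\sigma(\vv)$ is non-empty exactly when $n\geq0$. It is then a hyperk\"ahler variety of $\mathrm{K3}^{[n]}$-type, and the Mukai homomorphism computes its second cohomology. For sheaves this is due to Mukai, O'Grady, Huybrechts, Yoshioka and others, and for complexes to Bayer and Macr\`i \cite{BM14}. It is the Main Theorem of Bottini's paper \cite{Bot21}, where it is proved by wall-crossing.

In characteristic $p$ one can lift the moduli space, but a lift says little about $p$-torsion or about the cohomology of differential forms. Charles \cite{Cha16} used lifting to obtain the $\ell$-adic isometry for moduli spaces of sheaves, and Fu and Li \cite{FL21} added a crystalline isometry when $p\nmid\vv^2$. Two-dimensional moduli spaces are treated in \cite{LO15}. Yang \cite{Yan} developed a theory of varieties of $\mathrm{K3}^{[n]}$-type for $p>n+1$. For $p\leq n$ we know of no earlier result deciding whether the Hodge numbers are the complex ones, even for Hilbert schemes of K3 surfaces.

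Our aim is to remove the restrictions on $p$, and to locate the cases where the complex picture breaks down. Let $k$ be algebraically closed of characteristic $p>0$, with ring of Witt vectors $W$. Write $\Halg=\Z\oplus\NS(X)\oplus\Z$, and set
\[
q(X):=\begin{cases}p^a&\text{if $X$ is supersingular of Artin invariant $a$,}\\ \infty&\text{if $X$ has finite height.}\end{cases}
\]
The surface is \emph{superspecial} if $q(X)=p$. We call the pair $(X,\vv)$ \emph{exceptional} if $X$ is superspecial and $(\vv,\Halg)\subset p\Z$. A smooth projective variety is \emph{hyperk\"ahler} if it is simply connected and $H^0(\Omega^2)$ is spanned by a symplectic form. Finally, $h^{i,j}=\dim H^j(\Omega^i)$, and $h^{i,j}_n$ denotes this number for the Hilbert scheme of $n$ points on a complex K3 surface.

\begin{Thm}[Main Theorem]\label{thm:main}
Let $X$ be a K3 surface over $k$. Let $\vv\in\Halg$ be primitive with $\vv^2=2n-2$, let $\sigma\in\Stab^\dagger(X)$ be $\vv$-generic, and put $M=M_\sigma(\vv)$.
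\begin{enumerate}[{\rm(1)}]
\item $M$ is non-empty if and only if $n\geq0$. It is then a smooth, projective, simply connected symplectic variety of dimension $2n$, and it lifts to a variety of $\mathrm{K3}^{[n]}$-type in characteristic zero.
\item If $n\geq1$, the Mukai homomorphism induces an isometry of $F$-crystals
\[
H^2_\crys(M/W)/\mathrm{torsion}\ \cong\ \begin{cases}\vv^\perp&\text{if }n\geq2,\\ \vv^\perp/W\vv&\text{if }n=1,\end{cases}
\]
with $\vv^\perp\subset H^*_\crys(X/W)$. The same holds with $\Z_\ell$-coefficients for $\ell\neq p$.
\item If $n\geq2$, the following are equivalent:
\begin{enumerate}[{\rm(a)}]
\item $h^{i,j}(M)=h^{i,j}_n$ for all $i,j$;
\item the Hodge--de Rham spectral sequence of $M$ degenerates at $E_1$;
\item $n<q(X)$.
\end{enumerate}
When they hold, $H^*_\crys(M/W)$ is torsion-free.
\item Let $n\geq2$. If $(X,\vv)$ is not exceptional, then $M$ is hyperk\"ahler, $H^2_\crys(M/W)$ is torsion-free, the deformation ring of $M$ is $W[[t_1,\dots,t_{21}]]$, and $h^{i,j}(M)=h^{i,j}_n$ for all $i<q(X)$. If $(X,\vv)$ is exceptional and $p$ is odd, then $M$ does not lift to $W_2(k)$.
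\end{enumerate}
\end{Thm}

Part (1) and the $\ell$-adic statement in (2) follow from the complex theorem by known lifting arguments. The contribution of this paper is the rest. For surfaces of finite height all the expected statements hold for every $p$ and $n$, whereas the superspecial surface gives the following.

\begin{Cor}\label{cor:intro}
\begin{enumerate}[{\rm(1)}]
\item Let $n\geq2$. All moduli spaces as above of dimension $2n$ in characteristic $p$ have the complex Hodge numbers if and only if $p>n$.
\item If $X$ is superspecial, the Hilbert scheme $X^{[p]}$ lifts to $W_2(k)$, but its Hodge--de Rham spectral sequence does not degenerate.
\item For each odd $p$ there is a moduli space as above, of dimension $2p+2$, which lifts to characteristic zero but not to $W_2(k)$.
\end{enumerate}
\end{Cor}

Deligne and Illusie \cite{DI87} asked whether liftability to $W_2(k)$ forces degeneration in every dimension. The first counterexamples, of a quite different nature, are due to Petrov \cite{Pet}. Some questions remain open when $n\geq q(X)$. In that range we do not compute all the Hodge numbers or decide whether $H^*_\crys(M/W)$ has torsion, and for exceptional pairs we do not determine $h^{2,0}$.

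Let us outline the proof. Markman \cite{Mar02} showed that the diagonal of $M$ is a Chern class of the relative Ext complex of the universal family. Over $\C$ he deduced that $H^*(M,\Z)$ is even and torsion-free, using the K\"unneth theorem for the topological $K$-theory of $X$ \cite{Mar07}; see also \cite{Tot20}. We follow this strategy. Chern characters are of no use for small $p$ because of their denominators, so we need a substitute for topological $K$-theory. For smooth projective varieties $Y,Y'$ and classes $E\in K_0(X\times Y)$, $G\in K_0(X\times Y')$, let
\[
E*G:=R\pr_*(E\otimes G)\in K_0(Y\times Y'),\qquad \Hg(Y):=\bigoplus_{i,j}H^j(Y,\Omega^i_Y).
\]

\begin{Thm}[Theorem \ref{thm:parity}]
Assume that $H^{\mathrm{odd}}(Y,\cO_Y)=0$. If $i+j$ is odd and $i<q(X)$, then the total Chern class of $E*G$ has no component in $H^j(Y,\Omega^i_Y)\otimes\Hg(Y')$.
\end{Thm}

The proof has three steps.
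\begin{enumerate}
\item We read Chern classes as coefficients of the characteristic polynomial of the Atiyah class, and hence as Witt vectors.
\item Topological Hochschild homology expresses these Witt vectors through a pairing on a complex of unipotent groups attached to $X$.
\item If $H^2(X,W_m\Omega^1_X)=0$, this complex is exact in degree one, which forces the first $m$ Witt components to be even.
\end{enumerate}
The vanishing in (3) holds for $p^m\leq q(X)$. That topological Hochschild homology sees the Artin invariant in this way was observed by Antieau and Bragg \cite{AB22}.

Sharpness is more elementary. There is a class $\varepsilon\in H^2(M,\cO_M)$ with $\varepsilon^n\neq0$. If $X$ is superspecial, Frobenius sends $\varepsilon$ to the de Rham class of a $2$-form, and the $p$-th power of a $2$-form is zero. For general Artin invariant we use rational curves to prove the following.

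\begin{Thm}[Theorem \ref{thm:supersingular}]
If $n\geq q(X)$, the map $H^{2q(X)}(M,\cO_M)\to H^{2q(X)}_\dR(M)$ induced by Frobenius is not injective.
\end{Thm}

\subsection*{Structure of the paper}
Sections \ref{sec:K3} and \ref{sec:moduli} collect what we need about K3 surfaces, moduli spaces and their lifts. Section \ref{sec:mukai} treats the crystalline Mukai homomorphism. The parity theorem occupies Section \ref{sec:parity}, and the negative results occupy Section \ref{sec:supersingular}. Section \ref{sec:proof} assembles the Main Theorem.

\section{Review: K3 surfaces in positive characteristic}\label{sec:K3}

This section lists the known facts about $X$ that will be used. Put $H=H^2_\crys(X/W)$, with its Frobenius $F$, and $N=\NS(X)\otimes W\subset H$. By the Tate conjecture \cite{MP15,KM16}, the surface $X$ has infinite height if and only if it has Picard number $22$. In that case $\NS(X)$ has discriminant $-p^{2a}$, where $a$ is the Artin invariant.

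\begin{Prop}\label{prop:K3}
\begin{enumerate}[{\rm(1)}]
\item {\rm\cite[\S1]{Del81}, \cite[\S\S1--2]{Ogu79}.} The Hodge numbers of $X$ are the complex ones, $H$ is free and unimodular, and $H/pH=H^2_\dR(X)$. The Hodge filtration satisfies $\Fil^2=(\Fil^1)^\perp$. The map $\NS(X)/p\to H^2_\dR(X)$ is injective. So is $\NS(X)/p\to H^1(X,\Omega^1_X)$, unless $X$ is superspecial.
\item {\rm\cite[II.7.2]{Ill79}.} If $X$ has finite height, then $H^2(X,W\Omega^1_X)=0$. If $X$ is supersingular, then $pH\subset N$ and $H/N$ has length $a$. Moreover, $d\colon H^2(X,W\cO_X)\to H^2(X,W\Omega^1_X)$ is then surjective, and its kernel is a complement to $V^aH^2(X,W\cO_X)$.
\item {\rm(Bogomolov--Mumford; see \cite[\S1]{LL12}).} The group $\NS(X)$ is generated by classes of rational curves.
\item {\rm\cite[Appendix A]{LO15}, \cite[Proposition 1.5]{Cha16}.} Given four line bundles on $X$, one of them ample, there is a projective lift of $X$ over a finite extension of $W$ to which all four extend.
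\end{enumerate}
\end{Prop}

The group $H^2(X,W_m\Omega^1_X)$ is the quotient of $H^2(X,W\Omega^1_X)$ by the images of $V^m$ and $dV^m$. Hence (2) gives
\begin{equation}\label{eq:witt}
H^2(X,W_m\Omega^1_X)=0\qquad\text{whenever }p^m\leq q(X).
\end{equation}

Let $\widetilde H=H^0_\crys(X/W)(-1)\oplus H\oplus H^4_\crys(X/W)(1)$, with the Mukai pairing $((r,c,s),(r',c',s'))=c\cdot c'-rs'-r's$. It is unimodular. By (1), a primitive vector of $\Halg$ remains primitive in $\widetilde H$.

\section{Review: Moduli spaces and their lifts}\label{sec:moduli}

Here we lift $M$ to characteristic zero and record what follows at once. We use the definitions of \cite[\S2]{Bot21}, which make sense over $k$. In particular $\sigma_{\omega,B}$ denotes the geometric stability condition with central charge $Z_{\omega,B}=(e^{B+i\omega},-)$. Our input is the complex theorem.

\begin{Thm}[{\cite[Theorem 1.1]{Bot21}}]\label{thm:complex}
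Over $\C$, let $\vv$ be primitive with $\vv^2=2n-2\geq-2$, and let $\sigma\in\Stab^\dagger$ be $\vv$-generic. Then $M_\sigma(\vv)$ is a smooth projective variety deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface. For $n\geq 2$ the Mukai homomorphism $\theta$ is a Hodge isometry from $\vv^\perp$ to $H^2(M_\sigma(\vv),\Z)$. For $n=1$ the same holds with $\vv^\perp/\Z\vv$.
\end{Thm}

The isometry statement gives the Fujiki relation
\begin{equation}\label{eq:fujiki}
\int\theta(\gamma)^{2n}=\frac{(2n)!}{2^nn!}\,(\gamma,\gamma)^n,\qquad\gamma\in\vv^\perp .
\end{equation}
In characteristic $p$ the quadratic form on $H^2$ is the one transported from a lift.

A spherical twist acts on each Mukai lattice as the reflection in an algebraic class, compatibly with $\theta$. So the Main Theorem is unchanged if we apply spherical twists to $(\vv,\sigma)$.

\begin{Prop}\label{prop:lift}
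Let $n\geq0$. After applying spherical twists, there are a finite extension $W'$ of $W$, a lift $\cX/W'$ of $X$, and a smooth projective relative moduli space $\cM/W'$ with special fibre $M$, whose geometric generic fibre is as in Theorem \ref{thm:complex}.
\end{Prop}

\begin{proof}
Bridgeland's analysis of the boundary of the geometric chamber \cite[\S\S12--13]{Bri08} does not use the characteristic; compare \cite{MYY18}. It provides a product of spherical twists taking $\sigma$ to the closure of that chamber. Moving within the chamber of $\vv$, we may assume that $\sigma=\sigma_{\omega,B}$ with $\omega,B$ rational, and that $Z_{\omega,B}(\delta)\notin\mathbb R_{\leq0}$ for all $\delta$ of square $-2$ and positive rank. Lift $X$ together with $\omega$, $B$ and $c_1(\vv)$.

For $t\gg0$ the conditions $\sigma_{t\omega,B}$ on the fibres form a stability condition over $W'$ \cite[Theorem 1.3]{BL21}. For $t\geq1$ no class of square $-2$ on a geometric fibre has central charge zero. Classes of stable objects have square at least $-2$, so the support property holds locally uniformly in $t$ \cite[Lemma 8.1]{Bri08}. The deformation theorem \cite[Theorem 22.2]{BL21} therefore lets us take $t=1$.

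The Jordan--H\"older factors of a strictly semistable object on the geometric generic fibre would specialize to semistable objects on $X$, with strictly semistable direct sum. So there is no such object of class $\vv$. By \cite[Theorem 21.24]{BL21}, the relative moduli stack is a $\mathbb G_m$-gerbe over a proper algebraic space $\cM$. For $E$ stable, the trace $\Ext^2(E,E)\to H^2(\cO)$ is bijective by Serre duality, and it takes the obstruction of $E$ to that of $\det E$ \cite{LO22}. Hence $\cM$ is smooth over $W'$. Theorem \ref{thm:complex} applies to its geometric generic fibre, by the Lefschetz principle.

It remains to find a class in $\vv^\perp\cap\Halg$ whose determinant line bundle is ample on $M$. We can then repeat the construction, lifting this class as well. For $n=1$, $M$ is a K3 surface, and the Bayer--Macr\`i class is ample because it is positive on curves and has positive square. For $n\geq2$ we argue as in \cite[\S7]{BM14}. The lattice-theoretic \cite[Lemma 7.3]{BM14} moves $\sigma$ within its chamber so that some primitive isotropic $\ww$ has the same phase as $\vv$ and has no strictly semistable objects. The Fourier--Mukai transform to the twisted K3 surface $M_\sigma(\ww)$ takes our objects to shifts of slope-stable twisted bundles. The moduli space of the latter is quasi-projective, with a determinantal polarization, by \cite[Theorem 1.1]{Lan14} applied to an Azumaya algebra.
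\end{proof}

From now on $n\geq1$. Choose a Brauer--Severi scheme over $\cM$ of relative dimension $e>0$ representing the gerbe, and let $\pi\colon P\to M$ be its special fibre. There is a universal complex $\cE$ on $X\times P$, defined also on the lift, which restricts to $E\boxtimes\cO(1)$ over the point $[E]\in M$. Note that $\pi^*$ is bijective on $H^*(\cO)$ and on $H^0(\Omega^*)$.

Take dual generators $\eta_X\in H^0(\cX,\Omega^2)$ and $\varepsilon_X\in H^2(\cX,\cO)$. The correspondence $c_2(\cE)$ sends them to classes $\eta\in H^0(\cM,\Omega^2)$ and $\varepsilon\in H^2(\cM,\cO)$.

\begin{Lem}\label{lem:epsilon}
The variety $M$ is connected and simply connected, $\eta|_M$ is symplectic, and $\varepsilon^n\neq0$ in $H^{2n}(M,\cO_M)$.
\end{Lem}

\begin{proof}
The first two properties specialize from the geometric generic fibre. There, \eqref{eq:fujiki} gives $\int\eta^n\varepsilon^n=n!$. The Pfaffian $\eta^n/n!$ is a regular form on $\cM$, and it pairs to $1$ with $\varepsilon^n$. So both are non-zero on $M$. The Pfaffian has no zero on the generic fibre and does not vanish along $M$, so it has no zero. Finally $d\eta=0$, since this holds on the generic fibre.
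\end{proof}

\begin{Lem}\label{lem:diagonal}
In $\mathrm{CH}^{2n}(P\times P)$ we have $(\pi\times\pi)^*[\Delta_M]=c_{2n}(-\cE^\vee*\cE)$.
\end{Lem}

\begin{proof}
Away from the irreducible subvariety $P\times_MP$, of codimension $2n$, the class $-\cE^\vee*\cE$ is that of a vector bundle of rank $2n-2$. So its $c_{2n}$ is an integer multiple of $[P\times_MP]$. The multiple can be computed in $\ell$-adic cohomology, hence on the lift. There it is $1$, by Markman's theorem \cite[Theorem 1]{Mar02} in the form for complexes given in \cite{MZ20}.
\end{proof}

\section{The crystalline Mukai homomorphism}\label{sec:mukai}

In this section we prove part (2) of the Main Theorem. Write $\vv=(r,c,s)$ and $c_1(\cE)=c+\lambda$, with $\lambda\in\Pic(P)$. Define $\theta\colon\widetilde H\to H^2_\crys(P/W)$ by
\begin{equation}\label{eq:theta}
\theta(\gamma)=\pr_*(c_2(\cE)\gamma)-(c,\gamma)\lambda\qquad\text{for }\gamma\in H,
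\end{equation}
and by $\theta(v(G))=c_1(R\pr_*(\cE\otimes G^\vee))$ for $G=\cO_X$ and $G=\cO_x$. This map commutes with Frobenius. After inverting $p$ it is the usual map $\gamma\mapsto[\pr_*(v(\cE)\gamma^\vee)]_1$, where $v(\cE)=\ch(\cE)\sqrt{\mathrm{td}_X}$ and $[-]_j$ is the component in $H^{2j}$.

The degree of $\theta(\gamma)$ on a fibre of $\pi$ is $-(\vv,\gamma)$. Since $\vv$ is primitive in $\widetilde H$, some $\xi\in\theta(\widetilde H)$ has degree one. By Leray--Hirsch,
\begin{equation}\label{eq:LH}
H^*(P)=\bigoplus_{i=0}^e\pi^*H^*(M)\cdot\xi^i
\end{equation}
in de Rham cohomology, and hence in crystalline cohomology, with $\pi^*$ injective. In particular $\theta$ maps $\vv^\perp$ to $H^2_\crys(M/W)$.

\begin{Thm}\label{thm:mukai}
The map $\theta\colon\vv^\perp\to H^2_\crys(M/W)/\mathrm{torsion}$ is surjective and preserves the quadratic forms. Its kernel is zero if $n\geq2$, and $W\vv$ if $n=1$.
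\end{Thm}

\begin{proof}
Everything but surjectivity follows from Theorem \ref{thm:complex} and the comparison with the de Rham cohomology of the generic fibre \cite{BO83}. We work modulo torsion, and first show that
\[
\nu_j(\gamma):=j!\,[\pr_*(v(\cE)\gamma^\vee)]_j
\]
is integral for all $j\geq0$ and $\gamma\in\widetilde H$. For $\gamma=v(\cO_X)$ or $v(\cO_x)$, it is $j!\ch_j$ of an element of $K_0(P)$. For $\gamma\in H$, it is $\pm\pr_*([\log c(\cE)]_{j+1}\gamma)$. Write $c(\cE)=u_0+u_2+u_4$ with $u_i\in H^i(X)\otimes H^*(P)$. The component of $\log c(\cE)$ in $H^2(X)\otimes H^*(P)$ is $u_2/u_0$, which is integral.

Let $\gamma_b,\gamma^b$ be dual bases of $\widetilde H$. By Grothendieck--Riemann--Roch, the component of $\ch_{j+1}(-\cE^\vee*\cE)$ in $H^2(P)\otimes H^{2j}(P)$ is $\pm\frac1{j!}\sum_b\theta(\gamma_b)\otimes\nu_j(\gamma^b)$. Since $\log c=\sum_{j\geq0}(-1)^jj!\ch_{j+1}$, the component of $c(-\cE^\vee*\cE)$ in $H^2(P)\otimes H^*(P)$ is
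\[
\sum_{j,b}\pm\,\theta(\gamma_b)\otimes\Big(\nu_j(\gamma^b)\cdot c\big(-\cE^\vee*\cE|_{\mathrm{pt}\times P}\big)\Big).
\]
It lies in $\theta(\widetilde H)\otimes H^*(P)$. For $y\in H^2_\crys(M/W)$, Lemma \ref{lem:diagonal} gives
\[
\pi^*y=\pr_{1*}\big(c_{2n}(-\cE^\vee*\cE)\cdot\pr_2^*(\pi^*y\cdot\xi^e)\big).
\]
So $\pi^*y=\theta(\gamma)$ for some $\gamma\in\widetilde H$. Restricting to a fibre of $\pi$ shows that $\gamma\in\vv^\perp$.
\end{proof}

\section{Hodge numbers: Parity of Chern classes}\label{sec:parity}

We say that a class in $H^j(Y,\Omega^i_Y)$ has \emph{weight} $i$, and that it is \emph{even} or \emph{odd} according to the parity of $i+j$. The purpose of this section is to prove the next theorem and to apply it to the diagonal of $M$.

\begin{Thm}\label{thm:parity}
Let $Y,Y'$ be smooth projective varieties with $H^{\mathrm{odd}}(Y,\cO_Y)=0$, and let $E\in K_0(X\times Y)$ and $G\in K_0(X\times Y')$. If $i+j$ is odd and $i<q(X)$, then $c(E*G)$ has no component in $H^j(Y,\Omega^i_Y)\otimes\Hg(Y')$.
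\end{Thm}

\subsection{Chern classes as determinants}
Derived schemes are modelled on animated (simplicial) commutative $k$-algebras. We use the d\'ecalage isomorphisms $\LSym^i(Q[1])=\Lambda^iQ[i]$ and $\LSym^i(Q[2])=\Gamma^iQ[2i]$ for a vector bundle $Q$ \cite[I.4.3.2]{Ill71}. Call an affine derived scheme \emph{even} if its ring of functions has no odd homotopy groups. The basic example is
\[
\A^d[-2]:=\Spec\LSym(k^d[2]),
\]
the double loop space of $\A^d$ at the origin.

For $Y$ smooth let $\fT Y=\Spec_Y\LSym(\Omega^1_Y[1])$. Then
\[
\pi_bR\Gamma(\fT Y,\cO)=\bigoplus_iH^{i-b}(Y,\Omega^i_Y).
\]
So parity in $\Hg(Y)$ is the parity of $b$, and the weight is that of the scaling action on $\fT Y$. The Atiyah class of a vector bundle $Q$ is an endomorphism $x$ of its pull-back to $\fT Y$. Up to universal signs, the function $\det(1+x)$ is the total Chern class of $Q$. Indeed this holds for line bundles, and both sides are multiplicative in exact sequences, so the splitting principle applies.

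Now let $E,G$ be vector bundles on $X\times Y$ and $X\times Y'$. Their Atiyah classes in the directions of $Y$ and $Y'$ are endomorphisms $x$ over $X\times\fT Y$ and $y$ over $X\times\fT Y'$. Suppose that $E\otimes G$ has no higher cohomology on the fibres $X$. Then $E*G$ is a vector bundle. By base change to the first infinitesimal neighbourhood of the diagonal of $Y\times Y'$, its Atiyah class is induced by $x\otimes1+1\otimes y$. As $y$ vanishes on the classical truncation, $1+y$ is invertible. Thus
\begin{equation}\label{eq:det}
c(E*G)=\det(1+1\otimes y)\cdot\det\big(1+x\otimes(1+y)^{-1}\big),
\end{equation}
with determinants taken on $E*G$. The first factor is the component of weight zero on $Y$.

\subsection{Functions and forms}
We first deal with $H^*(\cO)$ and $H^0(\Omega^*)$, for which the size of $q(X)$ plays no role. The reduction to zero-cycles is in the spirit of \cite{MZ20}.

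\begin{Lem}\label{lem:birational}
Let $Y,Y'$ be any smooth projective varieties, and $E,G$ any classes as above.
\begin{enumerate}[{\rm(1)}]
\item $c(E*G)$ has no component in $H^{\mathrm{odd}}(Y,\cO_Y)\otimes\Hg(Y')$.
\item Its component in $H^0(Y,\Omega^1_Y)\otimes\Hg(Y')$ is zero, and its component in $H^0(Y,\Omega^2_Y)\otimes\Hg(Y')$ is a tensor of rank at most one.
\end{enumerate}
\end{Lem}

\begin{proof}
Write the image of $c(G)$ in $H^0(X,\Omega^*_X)\otimes\Hg(Y')$ as $\alpha(1+\eta_X\otimes\beta)$, with $\alpha,\beta\in\Hg(Y')$. In place of (2) we prove the following: modulo forms of degree at least three, the image of $c(E*G)$ in $H^0(Y,\Omega^*_Y)\otimes\Hg(Y')$ is $\alpha'(1+\tau\otimes\beta)$ for some $\alpha'\in\Hg(Y')$ and some $2$-form $\tau$. This assertion and (1) are stable under sums and differences in $E$. They are clear if $E$ is pulled back from $X$.

Both depend only on the restriction of $E$ to the generic point of $Y$. To see this, let $T\subset Y\times Y'$ be a subvariety of codimension $b$ not dominating $Y$. Its class has no component in $H^0(Y,\Omega^*_Y)\otimes\Hg(Y')$, since forms inject into forms on an open subset. Nor has it a component of weight zero on $Y$, by the argument of \cite[\S3.2]{CR11}. Namely, the class comes from $H^b_T(\Omega^b)$, which injects into its generic stalk. There it is the symbol with numerator $dt_1\wedge\dots\wedge dt_b$, for regular parameters $t_i$ along $T$, and we can choose $t_1$ to be a function on $Y$.

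Since $\Pic(X_{k(Y)})=\Pic(X)$, the group $K_0(X_{k(Y)})$ is generated by $K_0(X)$ and by closed points. A closed point of degree $d$ defines a rational map $Y\dashrightarrow X^{[d]}$, and pull-back along the closure of its graph preserves bidegrees. So we may assume that $Y=X^{[d]}$ and $E=\cO_\cZ$, with $\cZ$ the universal subscheme.

The assertion on forms can now be checked on the open subset of $X^d$ of distinct points, which is \'etale over $Y$. There the image of $c(E*G)$ is $\prod_i\alpha(1+\pr_i^*\eta_X\otimes\beta)$, as required.

For (1) we may take $G$ to be a vector bundle. Let $g=\det(1+y)$, a function on $X\times\fT Y'$. The component of $c(E*G)$ of weight zero on $Y$ is the norm of $g$ along the finite flat map $\cZ\to Y$. But $g$ is the same thing as a morphism
\[
\fT Y'\to\Map(X,\A^1)\cong\A^1\times\A^1[-2],
\]
where we use $R\Gamma(X,\cO_X)\cong k\oplus k[-2]$. So the norm is pulled back from $Y\times\Map(X,\A^1)$. The second factor is even and the norm has degree zero, so only even classes of $Y$ occur in it.
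\end{proof}

\subsection{A complex of unipotent groups}
Fix $m\geq1$ with $p^m\leq q(X)$, and let $C$ be the cyclic group of order $p^{m-1}$. We regard topological Hochschild homology as a genuine $C$-spectrum, and write $\TR^s=\THH^{C_{p^{s-1}}}$ for $s\leq m$. We need the following facts.
\begin{enumerate}[(T1)]
\item $\THH$ is a symmetric monoidal functor from $k$-linear stable categories to $\THH(k)$-modules \cite{BlM,NS18,AMN18}. As $\Perf(X)$ is self-dual, $\THH(X)$ is a compact self-dual $\THH(k)$-module. For an animated $k$-algebra $R$ we have $\THH(X_R)=\THH(X)\otimes_{\THH(k)}\THH(R)$, and this commutes with sifted colimits in $R$.
\item For a ring $R$, the spectrum $\THH(R)$ is connective and $\TR^s_0(R)=W_s(R)$. The map to $\THH_0(R)=R$ is $F^{s-1}$. There are natural cofibre sequences of $\TR^s$-modules $\THH_{hC_{p^{s-1}}}\to\TR^s\to\TR^{s-1}$ \cite{HM97}.
\item If $R$ is smooth over $k$, then $\TR^s_1(R)=W_s\Omega^1_R$ \cite{Hes96}.
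\end{enumerate}
By Zariski descent $\THH(X)$ is $(-2)$-connective, and $\TR^s_{-1}(X)$ is built from subquotients of $H^1(X,W_s\cO_X)=0$ and $H^2(X,W_s\Omega^1_X)$. So \eqref{eq:witt} gives
\begin{equation}\label{eq:TR}
\TR^s_{-1}(X)=0\qquad\text{for }s\leq m.
\end{equation}

By a \emph{unipotent group} we mean a smooth connected commutative unipotent group over $k$. Such a group is an affine space as a scheme, and a short exact sequence of such groups stays exact on points with values in any $k$-algebra. A bounded complex $U^\bullet$ of unipotent groups defines a functor $R\mapsto U^\bullet(R)$ from animated $k$-algebras to spectra, which commutes with sifted colimits.

\begin{Lem}\label{lem:complex}
There are a complex of unipotent groups $U^\bullet=[U^{-2}\to\dots\to U^2]$, a natural map $\TR^m(X_R)\to U^\bullet(R)$, and a natural pairing
\[
\langle-,-\rangle\colon U^\bullet(R)\otimes U^\bullet(R)\to W_m(R),
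\]
compatible with the pairing $\TR^m(X_R)^{\otimes2}\to\TR^m(R)\to W_m(R)$ induced by $R\Gamma(X,-\otimes-)$. Moreover, $U^0\to\ker(U^1\to U^2)$ is faithfully flat.
\end{Lem}

\begin{proof}
For a discrete $k$-algebra $R$, let $\underline W(R)=\tau_{\leq0}\THH(R)$. This is the Eilenberg--Mac Lane $C$-spectrum of a Green functor with values $W_1(R),\dots,W_m(R)$. Modules over $\underline W(k)$ form the derived category of an abelian category, with compact projective generators $(C/C')_+\otimes\underline W(k)$ for $C'\subset C$.

The module $D=\THH(X)\otimes_{\THH(k)}\underline W(k)$ is compact, and both $D$ and its dual are $(-2)$-connective. So $D^\vee$ is represented by a complex $Q_\bullet$ of finitely generated projective modules in degrees $[-2,2]$. Put
\[
U^\bullet(R):=\Hom(Q_\bullet,\underline W(R))\simeq\big(\THH(X)\otimes_{\THH(k)}\underline W(R)\big)^C.
\]
Each functor $U^j$ is a retract of a finite product of truncated Witt groups, hence a unipotent group. Truncation of $\THH(R)$ and self-duality of $\THH(X)$ give the map and the pairing. We extend both from polynomial algebras to animated algebras by sifted colimits.

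Let $R$ be semiperfect, that is, with surjective Frobenius. We claim that $\TR^s_{-1}(X_R)=0$ for $s\leq m$. As $\Omega^1_{R/\Z}=0$, descent gives $\THH_{-1}(X_R)=0$ and $\THH_{-2}(X_R)=H^2(X,\cO_X)\otimes R$. Therefore
\[
\pi_{-1}\THH(X_R)_{hC_{p^{s-1}}}=H_1\big(C_{p^{s-1}},H^2(X,\cO_X)\big)\otimes_kR.
\]
The ring $W_s(R)$ acts on this group through the surjection $F^{s-1}\colon W_s(R)\to R$. So the group is generated over $W_s(R)$ by classes coming from $k$. By \eqref{eq:TR} it maps to zero in $\TR^s_{-1}(X_R)$. The claim follows from (T2) by induction on $s$.

The fibre of $\TR^m(X_R)\to U^\bullet(R)$ is $(-1)$-connective, so this map is surjective on $\pi_{-1}$. Hence $U^\bullet(R)$ is exact in degree one for every semiperfect $R$. Every finitely generated $k$-algebra has a faithfully flat semiperfect extension, and the last assertion follows.
\end{proof}

\subsection{Characteristic polynomials}
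Let $Z,Z'$ be quasi-compact separated derived schemes over $k$. The ring of functions on $Z\times Z'$ is
\[
A=\bigoplus_b\pi_bR\Gamma(Z,\cO)\otimes\pi_{-b}R\Gamma(Z',\cO).
\]
Let $A^{\mathrm{ev}}$ be the subring formed by the terms with $b$ even.

\begin{Prop}\label{prop:charpoly}
Let $(E,x)$ and $(G,y)$ be vector bundles with endomorphisms on $X\times Z$ and $X\times Z'$, such that $E*G$ is a vector bundle. For $i<p^m$, the coefficient of $t^i$ in $\det(1+t\,x\otimes y\mid E*G)$ lies in $A^{\mathrm{ev}}$.
\end{Prop}

\begin{proof}
\textbf{Step 1: reduction to the pairing.}
We use the trace of an endomorphism in $\TR$ (compare \cite{LM12}), in the following form. An object with an endomorphism in a $k$-linear stable category $\mathcal C$ defines a functor $\Perf(k[t])\to\mathcal C$. Its \emph{class} is the image in $\TR^m_0(\mathcal C)$ of the Teichm\"uller element $[t]\in W_m(k[t])$. This class is natural and additive for direct sums. It is multiplicative for external tensor products, because $[t_1t_2]=[t_1][t_2]$.

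For vector bundles of rank $r$ over animated rings, the class defines a morphism $w\colon[\mathfrak{gl}_r/\mathrm{GL}_r]\to W_m$. It sends a diagonal matrix with entries $\lambda_i$ to $\sum_i[\lambda_i]$, and this determines it. Thus $w(z)$ is the $p$-typical part of the characteristic polynomial of $z$, viewed as a big Witt vector. Big Witt vectors over $\mathbb F_p$ are a product of $p$-typical ones. So the coefficients of $\det(1+tz)$ in degrees below $p^m$ are universal polynomials in the components of the $w(z^j)$, with $p\nmid j$.

Replacing $x,y$ by $x^j,y^j$, it suffices to show that $w(x\otimes y)\in W_m(A^{\mathrm{ev}})$. By Lemma \ref{lem:complex}, the classes of $(E,x)$ and $(G,y)$ give morphisms $u\colon Z\to\Omega^\infty U^\bullet$ and $u'\colon Z'\to\Omega^\infty U^\bullet$ with $w(x\otimes y)=\langle u,u'\rangle$.

\textbf{Step 2: an even quotient.}
Let $B^j\subset U^j$ be the image of $U^{j-1}$, a unipotent group. Then $U^\bullet$ has the subcomplex and quotient
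\[
K=[U^{-2}\to U^{-1}\to B^0],\qquad L=[U^0/B^0\to U^1\to U^2].
\]
The functor $S=\Omega^\infty L$ is an iterated fibre of morphisms of affine schemes, so it is an affine derived scheme. We claim that it is even.

The projection $L\to(U^2/B^2)[-2]$ gives a morphism $S\to\A^d[-2]$, where $d=\dim U^2/B^2$. Its fibre over the classical truncation $\Spec k$ is $\Omega^\infty[U^0/B^0\to U^1\to B^2]$. This is a classical scheme, because $U^1\to B^2$ is flat and, by Lemma \ref{lem:complex}, so is $U^0/B^0\to\ker(U^1\to B^2)$. Hence $S$ is flat over $\A^d[-2]$, which proves the claim.

\textbf{Step 3: splitting the pairing.}
The spectrum $K(R)$ is connective for every $R$. Taking $R=\cO(S)$, we see that $\Omega^\infty U^\bullet\to S$ has a section $\iota$, not necessarily additive. So we can write $u=\iota f+g$ and $u'=\iota f'+g'$, where $f,f'$ take values in $S$ and $g,g'$ in $\Omega^\infty K$. In $W_m(A)$ we have
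\[
\langle u,u'\rangle=\langle\iota f,u'\rangle+\langle g,\iota f'\rangle+\langle g,g'\rangle .
\]
The first term is pulled back from $S\times Z'$, and the second from $Z\times S$. Both lie in $W_m(A^{\mathrm{ev}})$, since $S$ is even.

The third term is zero. Indeed, since $K$ is connective, $\Omega^\infty K\times\Omega^\infty K$ commutes with sifted colimits. So its map to $W_m$ is determined by its restriction to polynomial algebras $R$. For these $W_m(R)$ is discrete, and its elements are detected at $k$-points. But $\pi_0K(k)=0$, because $U^{-1}(k)\to B^0(k)$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
Choose $m\geq 1$ with $i<p^m\leq q(X)$. Modulo the ideal of classes of weight at least $p^m$ on $Y$, we show that $c(E*G)$ involves only even classes of $Y$. This property is stable under sums and differences in $E$ and in $G$. So we may assume that $E$ and $G$ are vector bundles. The relation $(1-[\cO_X(1)])^3=0$ expresses $[G]$ through arbitrarily positive twists of $G$, so we may also assume that \eqref{eq:det} holds.

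The first factor in \eqref{eq:det} involves only $H^*(Y,\cO_Y)$, which is even by hypothesis. The component of weight $b$ on $Y$ of the second factor is the coefficient of $t^b$ in $\det(1+t\,x\otimes(1+y)^{-1})$. For $b<p^m$ it is even, by Proposition \ref{prop:charpoly}.
\end{proof}

\subsection{Application to the moduli space}
To pass from $P$ to $M$ in Hodge cohomology we need the following condition:
\begin{equation}\label{eq:star}\tag{$*$}
\text{some class in $H^1(P,\Omega^1_P)$ is non-zero on the fibres of $\pi$.}
\end{equation}

\begin{Lem}\label{lem:star}
If $(X,\vv)$ is not exceptional, then \eqref{eq:star} holds.
\end{Lem}

\begin{proof}
If $p\nmid(\vv,\ww)$ for some $\ww\in\Halg$, use the determinant line bundle attached to $\ww$. Otherwise $p$ divides $r$ and $s$, so $c\notin p\NS(X)$, and $X$ is not superspecial. By Proposition \ref{prop:K3}(1) there is $\gamma\in H^1(X,\Omega^1_X)$ with $(c,\gamma)\neq0$. Then $\pr_*(c_2(\cE)\gamma)$ has degree $(r-1)(c,\gamma)\neq0$ on the fibres.
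\end{proof}

\begin{Cor}\label{cor:hodge}
If \eqref{eq:star} holds, then $h^{2,0}(M)=1$, and $h^{i,j}(M)=h^{i,j}_n$ for all $i<q(X)$ and all $j$.
\end{Cor}

\begin{proof}
If $\zeta$ is a class as in \eqref{eq:star}, then $\pi_*\zeta^e$ is a non-zero constant. So $\pi^*\colon\Hg(M)\to\Hg(P)$ is injective. The class of $\Delta_M$ is $\sum_b z_b\otimes z^b$, for dual bases of $\Hg(M)$. By Lemmas \ref{lem:diagonal} and \ref{lem:birational}, we get $H^{\mathrm{odd}}(M,\cO_M)=0$ and $h^{2,0}(M)\leq1$. Equality holds by Lemma \ref{lem:epsilon}.

Now Theorem \ref{thm:parity} applies with $Y=Y'=P$. It shows that, for $i<q(X)$, the cohomology of $\Omega^i_M$ is concentrated in degrees of one parity. A minimal complex of free $W'$-modules computing $R\Gamma(\cM,\Omega^i)$ then has zero differentials. So these Hodge numbers agree with those of the generic fibre.
\end{proof}

\section{Hodge numbers: Supersingular case}\label{sec:supersingular}

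We now show that the two restrictions met in Section \ref{sec:parity} are necessary. For a smooth variety, the map $f\mapsto f^p$ from $\cO$ to the de Rham complex induces a ring homomorphism $\kappa\colon H^*(\cO)\to H^*_\dR$. It is an edge map of the conjugate spectral sequence. The Frobenius of $H^*_\dR$ is the projection to $H^*(\cO)$ followed by $\kappa$.

\begin{Thm}\label{thm:supersingular}
Let $X$ be supersingular and $n\geq q=q(X)$. Then $\varepsilon^q\neq0$ in $H^{2q}(M,\cO_M)$, and $\kappa(\varepsilon^q)=0$. In particular the Hodge--de Rham spectral sequence of $M$ does not degenerate at $E_1$.
\end{Thm}

Let $\varphi=F/p$, acting on $H[1/p]$. It fixes $\NS(X)$, so it preserves $N$ and the dual lattice $N^\vee$. Write $\bar\theta\colon H\to H^2_\dR(P)$ for the reduction of \eqref{eq:theta}.

\begin{Lem}\label{lem:powers}
If $j\geq0$ and $\gamma\in p\,\varphi^{-j}H$, then $\bar\theta(\gamma)^{p^j}=0$.
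\end{Lem}

\begin{proof}
This is clear for $j=0$, so let $j\geq1$. Denote by $s_b$ the $b$-th power sum of the Chern roots, an integral polynomial in the Chern classes. Consider the $W$-linear map
\[
\psi\colon H\to H^{2p^j}_\dR(P),\qquad\psi(\gamma)=-\pr_*\big(s_{p^j+1}(\cE)\gamma\big).
\]
Let $\PP^1\to X$ be the normalization of a rational curve $\Gamma$. The pull-back of $\cE$ to $\PP^1\times P$ has class $Q_0+Q_1[\cO_{\mathrm{pt}}]$, with $Q_0,Q_1\in K_0(P)$. The splitting principle gives
\[
\begin{aligned}
c(Q_1[\cO_{\mathrm{pt}}])&=1+[\mathrm{pt}]\big(\operatorname{rk}Q_1-c_1(Q_1)+\cdots\big),\\
s_{b+1}(Q_1[\cO_{\mathrm{pt}}])&=(b+1)[\mathrm{pt}]\,s_b(Q_1).
\end{aligned}
\]
The first formula and \eqref{eq:theta} give $\bar\theta([\Gamma])=-c_1(Q_1)$. Modulo $p$, the second gives $\psi([\Gamma])=-s_{p^j}(Q_1)=-c_1(Q_1)^{p^j}$. Thus
\[
\bar\theta(\gamma)^{p^j}=\psi(\varphi^j\gamma)
\]
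for $\gamma=[\Gamma]$. Both sides are additive and semilinear for the $j$-th power of Frobenius. By Proposition \ref{prop:K3}(3) the identity holds on all of $N$. Finally $p\varphi^{-j}H\subset N$ by Proposition \ref{prop:K3}(2), and $\psi$ kills $pH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:supersingular}]
Write $q=p^a$, and let $L_j=H+\varphi^{-1}H+\dots+\varphi^{-j}H$. These lattices lie between $H$ and $N^\vee$, and $N^\vee/H$ has length $a$. Since $L_{j+1}=H+\varphi^{-1}L_j$, the sequence increases strictly until it becomes constant. Therefore $\varphi^{-1}L_a\subset L_a$. This is an equality, as both lattices have the same colength in $N^\vee$. Hence $FH=p\varphi H\subset pL_a$.

By Lemma \ref{lem:powers}, the additive map $\gamma\mapsto\bar\theta(\gamma)^q$ vanishes on $pL_a$. Choose $\gamma\in H$ mapping to $\varepsilon_X$. Then $\bar\theta(\gamma)$ maps to $\pi^*\varepsilon$ in $H^2(P,\cO_P)$, and so
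\[
\pi^*\kappa(\varepsilon^q)=\big(F\bar\theta(\gamma)\big)^q=\bar\theta(F\gamma)^q=0.
\]
By \eqref{eq:LH} we get $\kappa(\varepsilon^q)=0$, while $\varepsilon^q\neq0$ by Lemma \ref{lem:epsilon}. So the conjugate spectral sequence does not degenerate. By the Cartier isomorphism this means that $\dim H^*_\dR(M)<\dim\Hg(M)$.
\end{proof}

\begin{Prop}\label{prop:exceptional}
Let $p$ be odd, $n\geq2$, and $(X,\vv)$ exceptional. Then $\varepsilon$ is not in the image of $H^2_\dR(M)$, and $M$ does not lift to $W_2(k)$.
\end{Prop}

\begin{proof}
Here $p$ divides $r$ and $s$, and $c$ is non-zero in $H^2_\dR(X)$. The image of $N$ in $H^2_\dR(X)$ has codimension one and lies in $\Fil^1$, so it equals $\Fil^1$. As $c$ is orthogonal to it, $c$ spans $\Fil^2$. This has two consequences:
\begin{enumerate}[(i)]
\item $\theta(\vv^\perp)$ maps to zero in $H^2(M,\cO_M)$, because the $H$-component of an element of $\vv^\perp$ reduces into $\Fil^1$;
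\item if $\gamma\in H$ maps to $\varepsilon_X$, then $\bar\theta(\gamma)$ is non-zero on the fibres of $\pi$.
\end{enumerate}

Suppose that $z\in H^2_\dR(M)$ maps to $\varepsilon$. Then $\bar\theta(\gamma)-\pi^*z$ comes from $H^2(P,\Omega_P^{\geq1})$, and it is non-zero on the fibres by (ii). So \eqref{eq:star} holds. Since $q(X)=p>2$, Corollary \ref{cor:hodge} gives $\dim H^2_\dR(M)\leq23$. By Theorem \ref{thm:mukai}, $H^2_\dR(M)$ is then the reduction of $\theta(\vv^\perp)$. This contradicts (i), as $\varepsilon\neq0$.

If $M$ lifted to $W_2(k)$, its Hodge--de Rham spectral sequence would satisfy $E_1^{i,j}=E_\infty^{i,j}$ for $i+j<p$ \cite[Corollaire 2.4]{DI87}. In particular $H^2_\dR(M)\to H^2(M,\cO_M)$ would be surjective.
\end{proof}

\begin{Ex}\label{ex:exceptional}
Let $X$ be superspecial and $p$ odd. The function $\delta\mapsto p\delta^2/2$ is a non-degenerate quadratic form on $\NS(X)^\vee/\NS(X)\cong\mathbb F_p^2$, so it represents $1$. Hence there is $c\in p\NS(X)^\vee$ with $c^2/2=p+p^2t$ for some $t\in\Z$. The vector $\vv=(p,c,pt)$ is primitive, $\vv^2=2p$, and $(X,\vv)$ is exceptional.
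\end{Ex}

\section{Proof of the Main Theorem}\label{sec:proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) A stable object $E$ of class $\vv$ has $\dim\Ext^1(E,E)=2n$, so $n\geq0$ is necessary. The rest is Proposition \ref{prop:lift} and Lemma \ref{lem:epsilon}.

(2) The crystalline statement is Theorem \ref{thm:mukai}. The $\ell$-adic one follows from Theorem \ref{thm:complex} by smooth and proper base change.

(4) For a non-exceptional pair, Lemma \ref{lem:star} and Corollary \ref{cor:hodge} show that $M$ is hyperk\"ahler, and give the Hodge numbers of weight below $q(X)$. These weights always include $0$ and $1$. So $H^1_\dR(M)=0$, and $H^2_\crys(M/W)$ is torsion-free. Moreover $T_M\cong\Omega^1_M$ has $h^0=h^2=0$ and $h^1=21$, which determines the deformation ring. The exceptional case is Proposition \ref{prop:exceptional}.

(3) If (a) holds, then $\Hg(M)$ is even. This implies (b). It also implies $H^{\mathrm{odd}}_\dR(M)=0$, so the crystalline cohomology has no torsion. By Theorem \ref{thm:supersingular}, (b) implies (c).

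Assume (c). The pair is not exceptional, since otherwise $2\leq n<p$ and $p\mid2n-2$, which is impossible. By (4) we have $h^{i,j}(M)=h^{i,j}_n$ for $i\leq n$. Serre duality gives the same for $i>n$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
We always have $q(X)\geq p$, and a superspecial K3 surface exists in every characteristic. The Hilbert scheme $X^{[n]}$ is the moduli space for $(1,0,1-n)$ near the large volume limit, and it lifts to $W_2(k)$ because $X$ does \cite{Del81}. So (1) and (2) follow from part (3) of the Main Theorem. For (3), apply parts (1) and (4) to Example \ref{ex:exceptional}.
\end{proof}

\begin{thebibliography}{AMN18}

\bibitem[AB22]{AB22} Antieau, B., Bragg, D., Derived invariants from topological Hochschild homology, {\it Algebr. Geom.} {\bf 9} (2022), 364--399.

\bibitem[AMN18]{AMN18} Antieau, B., Mathew, A., Nikolaus, T., On the Blumberg--Mandell K\"unneth theorem for TP, {\it Selecta Math.} {\bf 24} (2018), 4555--4576.

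\bibitem[BL+21]{BL21} Bayer, A., Lahoz, M., Macr\`i, E., Nuer, H., Perry, A., Stellari, P., Stability conditions in families, {\it Publ. Math. IH\'ES} {\bf 133} (2021), 157--325.

\bibitem[BM14]{BM14} Bayer, A., Macr\`i, E., Projectivity and birational geometry of Bridgeland moduli spaces, {\it J. Amer. Math. Soc.} {\bf 27} (2014), 707--752.

\bibitem[BO83]{BO83} Berthelot, P., Ogus, A., $F$-isocrystals and de Rham cohomology I, {\it Invent. Math.} {\bf 72} (1983), 159--199.

\bibitem[BlM17]{BlM} Blumberg, A., Mandell, M., The strong K\"unneth theorem for topological periodic cyclic homology, eprint \texttt{arXiv:1706.06846}.

\bibitem[Bot21]{Bot21} Bottini, A., Stable sheaves on K3 surfaces via wall-crossing, eprint \texttt{arXiv:2103.09661}.

\bibitem[Bri08]{Bri08} Bridgeland, T., Stability conditions on K3 surfaces, {\it Duke Math. J.} {\bf 141} (2008), 241--291.

\bibitem[Cha16]{Cha16} Charles, F., Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture, {\it Ann. of Math. (2)} {\bf 184} (2016), 487--526.

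\bibitem[CR11]{CR11} Chatzistamatiou, A., R\"ulling, K., Higher direct images of the structure sheaf in positive characteristic, {\it Algebra Number Theory} {\bf 5} (2011), 693--775.

\bibitem[Del81]{Del81} Deligne, P., Rel\`evement des surfaces K3 en caract\'eristique nulle, {\it Surfaces alg\'ebriques}, Lecture Notes in Math. {\bf 868}, Springer, 1981, 58--79.

\bibitem[DI87]{DI87} Deligne, P., Illusie, L., Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, {\it Invent. Math.} {\bf 89} (1987), 247--270.

\bibitem[FL21]{FL21} Fu, L., Li, Z., Supersingular irreducible symplectic varieties, {\it Rationality of varieties}, Progr. Math. {\bf 342}, Birkh\"auser, 2021.

\bibitem[Hes96]{Hes96} Hesselholt, L., On the $p$-typical curves in Quillen's $K$-theory, {\it Acta Math.} {\bf 177} (1996), 1--53.

\bibitem[HM97]{HM97} Hesselholt, L., Madsen, I., On the $K$-theory of finite algebras over Witt vectors of perfect fields, {\it Topology} {\bf 36} (1997), 29--101.

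\bibitem[Ill71]{Ill71} Illusie, L., {\it Complexe cotangent et d\'eformations I}, Lecture Notes in Math. {\bf 239}, Springer, 1971.

\bibitem[Ill79]{Ill79} Illusie, L., Complexe de de Rham--Witt et cohomologie cristalline, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 12} (1979), 501--661.

\bibitem[KM16]{KM16} Kim, W., Madapusi Pera, K., 2-adic integral canonical models, {\it Forum Math. Sigma} {\bf 4} (2016), e28; erratum, {\bf 8} (2020).

\bibitem[Lan14]{Lan14} Langer, A., Semistable modules over Lie algebroids in positive characteristic, {\it Doc. Math.} {\bf 19} (2014), 509--540.

\bibitem[LL12]{LL12} Li, J., Liedtke, C., Rational curves on K3 surfaces, {\it Invent. Math.} {\bf 188} (2012), 713--727.

\bibitem[LO15]{LO15} Lieblich, M., Olsson, M., Fourier--Mukai partners of K3 surfaces in positive characteristic, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 48} (2015), 1001--1033.

\bibitem[LO22]{LO22} Lieblich, M., Olsson, M., Deformation theory of perfect complexes and traces, {\it Ann. K-Theory} {\bf 7} (2022), 651--694.

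\bibitem[LM12]{LM12} Lindenstrauss, A., McCarthy, R., On the Taylor tower of relative $K$-theory, {\it Geom. Topol.} {\bf 16} (2012), 685--750.

\bibitem[MP15]{MP15} Madapusi Pera, K., The Tate conjecture for K3 surfaces in odd characteristic, {\it Invent. Math.} {\bf 201} (2015), 625--668.

\bibitem[MZ20]{MZ20} Marian, A., Zhao, X., On the group of zero-cycles of holomorphic symplectic varieties, {\it \'Epijournal G\'eom. Alg\'ebrique} {\bf 4} (2020).

\bibitem[Mar02]{Mar02} Markman, E., Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces, {\it J. Reine Angew. Math.} {\bf 544} (2002), 61--82.

\bibitem[Mar07]{Mar07} Markman, E., Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces, {\it Adv. Math.} {\bf 208} (2007), 622--646.

\bibitem[MYY18]{MYY18} Minamide, H., Yanagida, S., Yoshioka, K., The wall-crossing behavior for Bridgeland's stability conditions on abelian and K3 surfaces, {\it J. Reine Angew. Math.} {\bf 735} (2018), 1--107.

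\bibitem[NS18]{NS18} Nikolaus, T., Scholze, P., On topological cyclic homology, {\it Acta Math.} {\bf 221} (2018), 203--409.

\bibitem[Ogu79]{Ogu79} Ogus, A., Supersingular K3 crystals, {\it Ast\'erisque} {\bf 64} (1979), 3--86.

\bibitem[Pet23]{Pet} Petrov, A., Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, eprint \texttt{arXiv:2302.11389}.

\bibitem[Tot20]{Tot20} Totaro, B., The integral cohomology of the Hilbert scheme of points on a surface, {\it Forum Math. Sigma} {\bf 8} (2020), e40.

\bibitem[Yan19]{Yan} Yang, Z., On irreducible symplectic varieties of $\mathrm{K3}^{[n]}$-type in positive characteristic, eprint \texttt{arXiv:1911.05653}.

\end{thebibliography}
\end{document}
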